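# Limit Hilbert–Kunz multiplicities and Higgs bundles on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hilbert–Kunz multiplicities of reductions modulo $p$ converge as $p\to\infty$ for all two-dimensional singularities, for all three-dimensional graded rings and, in every dimension, for all singularities with a torus action of complexity at most two. In particular, the limit $F$-signature function exists for every plane curve and for every trinomial. These results follow from a characteristic zero formula, in terms of logarithmic Higgs bundles, for the asymptotic cohomology of the Frobenius pullback of any vector bundle on a projective surface.

## 1. Introduction

For $f\in\mathbb Q[x_1,\dots,x_n]$ vanishing at the origin, Hernández [He] poses the problem of describing the $F$-pure threshold of the reduction $f_p$ as a function of $p$, and solves it for binomials. For every $f$, this function converges to the log canonical threshold [MTW]. The $F$-pure threshold is the first zero of a finer invariant, the $F$-signature function [BST]
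$$s(f_p^t)=\lim_{q=p^e\to\infty}q^{-n}\,\ell\big(\mathbb F_p[x]/(\mathfrak m^{[q]}:f^{\lceil tq\rceil})\big).$$
This in turn is computed by Hilbert–Kunz multiplicities [Mo],
$$e_{HK}(I)=\lim_{q\to\infty}q^{-\dim R}\,\ell(R/I^{[q]}).$$
It is a long-standing question whether these finer invariants have a limit as $p\to\infty$.

**Previous results.** Trivedi [Tr] proved convergence for standard graded rings of dimension two, using vector bundles on curves; see also [BLM]. To my knowledge, the other known cases are special families, for example:

- diagonal hypersurfaces [GM, CSTZ];
- binomials, and sums of known cases in disjoint variables [BCPT, Me];
- simple singularities [CR] and Grassmannians of two-planes [Ly].

The question is recorded as open, even for hypersurfaces, in [CR]. Ajit–Apsley [AA] and Luo–Polstra [LP] recently showed that the $F$-signatures of the reductions of a klt singularity are bounded away from zero, but this does not give convergence. The obstacle to extending Trivedi's method to projective surfaces is that slope stability does not control intermediate cohomology [Bre].

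**Conventions.** Let $k$ be algebraically closed of characteristic zero. We spread objects over $k$ out over $S=\operatorname{Spec}k_0$, where $k_0\subset k$ is a finitely generated subring, which we enlarge freely. A subscript $s$ denotes the geometric fibre at a closed point $s\in S$, and $p$ is its characteristic. A function $a(s)$ *converges* to $a$ if, for each $\varepsilon>0$, we have $|a(s)-a|<\varepsilon$ at all closed points of some dense open subset of $S$. For objects defined over $\mathbb Q$, this is convergence as $p\to\infty$.

**Theorem A.** *Let $R$ be a finitely generated $k$-algebra with an action of a torus $\mathbb T$, possibly trivial. Suppose that the general orbit in each irreducible component of $\operatorname{Spec}R$ has codimension at most two. Let $I$ be a $\mathbb T$-stable ideal that is primary to a maximal ideal. Then $e_{HK}(I_s)$ converges.*

No assumption is made on the singularities of $R$. Below, the Newton polytope of a polynomial is the convex hull of its exponent vectors.

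**Corollary B.**

1. *The limit Hilbert–Kunz multiplicity exists for every $\mathfrak m$-primary ideal at a closed point of a two-dimensional $k$-scheme of finite type.*
2. *It exists for every homogeneous $\mathfrak m$-primary ideal of a three-dimensional positively graded $k$-algebra of finite type. If the algebra is normal and Gorenstein, its limit $F$-signature exists.*
3. *Let $0\ne f\in k[x_1,\dots,x_n]$ vanish at the origin and have Newton polytope of dimension at most two. Then $s(f_s^t)$ converges uniformly in $t\in[0,1]$. This covers all polynomials in two variables, all quasi-homogeneous polynomials in three variables, and all trinomials.*

The main work is a theorem on surfaces. Let $X$ be a smooth projective surface and $V$ a vector bundle on $X$. An *alteration* is a generically finite surjection $\rho:Y\to X$ from a smooth projective surface.

Let $D\subset Y$ be a simple normal crossing (snc) divisor. A *logarithmic Higgs bundle* is a vector bundle $E$ with a linear map $\theta:E\to E\otimes\Omega^1_Y(\log D)$ satisfying $\theta\wedge\theta=0$. For $L$ ample, call a bundle with a Higgs field or a connection *$L$-negative* if every nonzero saturated invariant subsheaf has negative $L$-degree. On a smooth surface, saturated subsheaves of vector bundles are vector bundles.

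A *Higgs datum* for $V$ consists of:

- an alteration $\rho:Y\to X$, with an snc divisor $D$ and an ample divisor $L$ on $Y$;
- a nilpotent logarithmic Higgs bundle $(E,\theta)$ on $(Y,D)$;
- a Higgs morphism $\varphi:(E,\theta)\to(\rho^*V,0)$ such that $\ker\varphi$ and $E^\vee$ are $L$-negative.

We allow $E=0$. Taking the supremum over all Higgs data over $k$, put
$$\widehat h(V)=\sup\frac{\operatorname{ch}_2(E)}{\deg\rho}.$$

**Theorem C.** *Let $F$ denote absolute Frobenius. The numbers $p^{-2e}h^i(X_s,F^{e*}V_s)$ converge, uniformly in $e\ge1$. For $i=0,1,2$ the limits are, respectively,*
$$\widehat h(V),\qquad \widehat h(V)+\widehat h(V^\vee)-\operatorname{ch}_2(V),\qquad \widehat h(V^\vee).$$

To see the role of the Higgs field, let $X$ be a compact ball quotient and let $V=\Omega^1_X(-\frac14K_X)$, pulled back to a cover on which $\frac14K_X$ is integral. Then $\operatorname{ch}_2(V)=-K_X^2/48$, so Riemann–Roch produces no sections of $F^*V$. But the same twist of the uniformizing Higgs bundle $\Omega^1_X\oplus\mathcal O_X$ is a Higgs datum with $\operatorname{ch}_2=K_X^2/96>0$.

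The convergence question for arbitrary rings of dimension at least three is not settled here.

**Method.** We approximate the sections of $F^*V$ by a map $A\to F^*V$, where $A$ has bounded rank and $\operatorname{ch}_2(A)$ is at least $h^0(F^*V)$ up to a small error. A universal property of this map forces $A$ to carry a flat connection with regular singularities and nilpotent $p$-curvature. The Cartier transform then turns $A$ into a Higgs bundle in a bounded family. This Higgs bundle passes to characteristic zero, and from there to all other large primes.

The construction of $A$ is modelled on tilting [Bri] and on the Chern degree functions of [LR]. Frobenius pullbacks of tilt-stable objects are also studied in [LLPZ]. The regularity step is in the spirit of [An]. The principle that rigidity forces nilpotent $p$-curvature is due, for rigid local systems, to Esnault and Groechenig [EG].

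## 2. Preliminaries

### 2.1. Counting sections

Fix a very ample divisor $H$ on $X$ and write $\mathcal O(1)=\mathcal O(H)$. A subsheaf $\mathcal G\subset\mathcal O(t)^{\oplus N}$ of rank $r$ embeds in $\mathcal O(t)^{\oplus r}$. For $t\ge0$, restriction to a general curve in $|H|$ therefore gives
$$0\le h^0(\mathcal G)-h^0(\mathcal G(-1))\le r(tH^2+1).\tag{1}$$

**Lemma 2.1.** *Let $q=p^e$ and let $\rho$ be an alteration over $k$. With constants independent of $s$ and $e\ge1$,*
$$h^0(F^{e*}\rho^*V_s)=(\deg\rho)\,h^0(F^{e*}V_s)+O(q),$$
$$q^{-2}h^0(F^{e*}V_s)=p^{-2}h^0(F^*V_s)+O(1/p).$$

*Proof.* Embed $V$ in $\mathcal O(t)^{\oplus r}$, so that $F^{e*}V_s\subset\mathcal O(tq)^{\oplus r}$. For some $c$, the sheaf $\rho_*\mathcal O_Y$ contains $\mathcal O(-c)^{\oplus\deg\rho}$ and embeds in $\mathcal O(c)^{\oplus\deg\rho}$. The projection formula and (1) give the first estimate.

For the second, let $e\ge2$ and $\mathcal G=F^{e-1}_*\mathcal O$, so that $\mathcal G^\vee=F^{e-1}_*\omega_X^{1-q/p}$. Choose $c>2$ with $\omega_X^{-1}(c-2)$ ample. By Serre vanishing over $S$, both $\mathcal G(c)$ and $\mathcal G^\vee(c)$ are $0$-regular for large $p$, hence globally generated. So $\mathcal G$ contains $\mathcal O(-c)^{\oplus(q/p)^2}$ and embeds in $\mathcal O(c)^{\oplus(q/p)^2}$. Tensor with $F^*V_s$ and apply (1). ∎

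By this lemma, Serre duality, (1) and Riemann–Roch, Theorem C reduces to the assertion
$$p^{-2}h^0(F^*V_s)\longrightarrow\widehat h(V).\tag{2}$$

### 2.2. The inverse Cartier transform

Let $(Y,D)$ be a smooth projective surface with an snc divisor, over an algebraically closed field of characteristic $p$. Fix a lift of the pair to $W_2$, and put $\Theta=T_Y(-\log D)$.

A flat logarithmic connection on a bundle $M$ has a $p$-curvature $\psi:F^*\Theta\to\mathcal End(M)$, which is linear and horizontal and has commuting values [Ka]. Along a component $x=0$ of $D$, the residue satisfies
$$\operatorname{Res}^p-\operatorname{Res}=\psi(x\partial_x)|_{x=0}.\tag{3}$$

Choose logarithmic lifts of Frobenius on an affine cover $(U_\alpha)$. As in [DI], they give sections $\zeta_\alpha$ of $F^*\Theta\otimes\Omega^1_Y(\log D)$ on $U_\alpha$, and a Čech cocycle $(h_{\alpha\beta})$ with values in $F^*\Theta$, such that
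$$\zeta_\alpha-\zeta_\beta=\nabla^{\rm can}h_{\alpha\beta},\qquad \zeta_\alpha(F^*dx)\equiv x^{p-1}dx\ \text{ modulo exact forms}.\tag{4}$$

We use the following theorem of Ogus–Vologodsky and Schepler [OV, Sc], in the form of [LSYZ, Appendix].

> In ranks less than $p$, there is an equivalence $C^{-1}$ from nilpotent logarithmic Higgs bundles to flat logarithmic bundles with nilpotent $p$-curvature and nilpotent residues. On each $U_\alpha$ it acts as $F^*$ on the underlying bundles and morphisms. It commutes with duals and sends $(E,0)$ to $(F^*E,\nabla^{\rm can})$.

Thus $C^{-1}$ preserves kernels and matches saturated invariant subsheaves. Filtering $E$ so that $\theta$ vanishes on the graded pieces shows that $C^{-1}E$ and $F^*E$ have the same class in $K_0(Y)$. So $C^{-1}$ multiplies $c_1$ by $p$ and $\operatorname{ch}_2$ by $p^2$. In particular, $E$ is $L$-negative if and only if $C^{-1}E$ is.

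### 2.3. A lemma on formal connections

Let $\kappa$ be a field with a derivation $\partial$. Extend $\partial$ coefficientwise to $\kappa((x))$, and put $\mathsf e=x\,d/dx$. Let $Q$ be a finite-dimensional $\kappa((x))$-vector space with commuting operators $\mathsf e,\partial$ satisfying the Leibniz rule. For a $\kappa[[x]]$-lattice $\Lambda_0\subset Q$, put
$$\Lambda_{l+1}=\Lambda_l+\mathsf e\Lambda_l+\partial\Lambda_l,\qquad \operatorname{gr}_l=\Lambda_l/\Lambda_{l-1},\qquad\Lambda_{-1}=0.$$
Then $\operatorname{gr}=\bigoplus\operatorname{gr}_l$ is a graded module over the polynomial ring $\kappa[[x]][\mathsf e,\partial]$, generated in degree zero. So if $\operatorname{gr}_{l+1}=\mathsf e\operatorname{gr}_l$ for one $l$, the same holds for all larger $l$.

**Lemma 2.2.** *If $\operatorname{char}\kappa=0$, then $\operatorname{gr}_{l+1}=\mathsf e\operatorname{gr}_l$ for some $l$.*

*Proof.* The assertion says that the support of $\operatorname{gr}$ meets $\{\mathsf e=0\}$ only inside $\{\partial=0\}$. This support is the characteristic variety of the differential module $\bigcup\Lambda_l$, so it can only shrink when $\Lambda_0$ shrinks. It is unchanged when $\Lambda_0$ is replaced by $x^a\Lambda_0$. Hence it is independent of the lattice. The assertion can also be checked after a finite extension of $\kappa((x))$.

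By the Turrittin–Levelt theorem [Le] for the operator $\mathsf e$, we may therefore assume that $Q=\bigoplus Q_g$, with distinct $g\in x^{-1}\kappa[x^{-1}]$, where $\mathsf e_g=\mathsf e-\mathsf e(g)$ preserves a lattice $\Lambda_g\subset Q_g$. By shearing, we may assume that no two eigenvalues of $\mathsf e_g$ on $\Lambda_g/x\Lambda_g$ differ by a nonzero integer.

The space $Q_g$ consists of the vectors whose $\mathsf e_g$-orbit lies in a lattice. The operator $\partial_g=\partial-\partial(g)$ commutes with $\mathsf e_g$, so it preserves $Q_g$. Suppose it has a pole of exact order $a>0$ on $\Lambda_g$. Its leading term is then a nonzero $\kappa$-linear map
$$\Lambda_g/x\Lambda_g\to x^{-a}\Lambda_g/x^{1-a}\Lambda_g$$
commuting with $\mathsf e_g$. This contradicts the condition on eigenvalues. Hence $\partial_g\Lambda_g\subset\Lambda_g$.

Take $\Lambda_0=\bigoplus\Lambda_g$. The summand with $g=0$ contributes nothing in positive degrees. If $g$ has a pole of order $a>0$, then so does $\mathsf e(g)$, while $\partial(g)$ has a pole of order at most $a$. On this summand $\Lambda_l=x^{-la}\Lambda_g$, and $\mathsf e:\operatorname{gr}_l\to\operatorname{gr}_{l+1}$ is multiplication by $\mathsf e(g)$, which is surjective. ∎

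## 3. The lower bound

Let $L$ be ample on $Y$, and choose $c\ge0$ such that $\Omega^1_Y(\log D)$ embeds in a sum of copies of $\mathcal O(cL)$. In this section the slope of a sheaf is $c_1\cdot L$ divided by its rank.

**Lemma 3.1.** *A bundle $M$ of rank $r>0$ with a logarithmic Higgs field or connection has a nonzero saturated invariant subsheaf of slope at least $\mu_{\max}(M)-rcL^2$.*

*Proof.* Let $M'$ be the first step of the Harder–Narasimhan filtration after which the slope drops by more than $cL^2$. If there is none, take $M'=M$. The induced map $M'\to(M/M')\otimes\Omega^1_Y(\log D)$ is linear, and it vanishes by comparison of slopes. ∎

**Lemma 3.2.** *Consider a Higgs datum in characteristic $p$, with $(Y,D)$ liftable to $W_2$. If $p$ is large in terms of $\operatorname{rk}E$, $\operatorname{rk}V$, $cL^2$ and $K_Y\cdot L$, then*
$$h^0(F^*\rho^*V)\ge\chi(F^*E).$$

*Proof.* Assume $r=\operatorname{rk}E>0$ and put $M=C^{-1}E$. The map $M\to F^*\rho^*V$ has kernel $C^{-1}(\ker\varphi)$. Nonzero saturated invariant subsheaves of this kernel, and of $M^\vee$, have degree at most $-p$. By Lemma 3.1, both bundles have $\mu_{\max}\le-p/r+rcL^2$. For large $p$, the kernel therefore has no sections, and $H^2(M)=\operatorname{Hom}(\omega_Y^{-1},M^\vee)^*=0$. Hence
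$$h^0(F^*\rho^*V)\ge h^0(M)\ge\chi(M)=\chi(F^*E).\qquad∎$$

The $L$-negativity of a Higgs bundle is an open condition in families. As for stability [HL, 2.3.1], this follows from Grothendieck's boundedness lemma and properness of the relative Quot scheme, on which invariance is a closed condition. So a Higgs datum over $k$ reduces to a Higgs datum at general $s$. After shrinking, $S$ is smooth over $\mathbb Z$, so $(Y_s,D_s)$ lifts to $W_2$.

Since $\chi(F^*E_s)=p^2\operatorname{ch}_2(E)+O(p)$, Lemmas 3.2 and 2.1 give
$$\liminf_s\ p^{-2}h^0(F^*V_s)\ge\widehat h(V).\tag{5}$$
In particular, $\widehat h(V)$ is finite.

## 4. The upper bound

Let $\bar h=\limsup_s p^{-2}h^0(F^*V_s)$. Choose closed points $s_n$ along which this value is the limit, such that every dense open subset of $S$ contains all but finitely many of them. Fix a nonprincipal ultrafilter on the indices. The ultraproduct $\mathbb K$ of the fields $\overline{k_0(s_n)}$ is algebraically closed and contains $k_0$.

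For an $S$-scheme $Z$ of finite type, $Z(\mathbb K)$ is the ultraproduct of the sets $Z(\overline{k_0(s_n)})$. Thus a variety, divisor, coherent sheaf or morphism over $\mathbb K$ specializes to a sequence of such objects. Conversely, every sequence drawn from a family of finite type arises in this way. We call these sequences *bounded*. A constructible property holds over $\mathbb K$ if and only if it holds for almost all $n$, in the sense of the ultrafilter. A bounded snc pair lifts to $W_2$, because it spreads out over a base smooth over $\mathbb Z$.

We now drop $s_n$ from the notation, and all assertions are made for almost all $n$. Put $W=F^*V$ and fix $0<\delta<1$. The symbol $C_0$ denotes constants depending only on $(X,H,V)$. Constants in $O(\cdot)$ may also depend on $\delta$ and on bounded objects already chosen, but not on $n$. We write $H$ also for its pullbacks.

### Step 1. Truncating $W$

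On $X$, put $\deg\mathcal G=c_1(\mathcal G)\cdot H/H^2$ and $\mu=\deg/\operatorname{rk}$, so that $\mu(\mathcal O(t))=t$. Fix $c\ge1$ such that $T_X(c)$ and $\Omega^1_X\otimes T_X(c)$ are globally generated. Put $m=\lfloor\delta p/c\rfloor$, and for $0\le i\le m$ put
$$u_i=\lceil\delta p\rceil+c(m-i),\qquad v_i=\lceil\delta p\rceil+ci.$$
These integers lie between $\delta p$ and $2\delta p+1$.

Let $\mathcal N_i$ be the class of complexes $B\in D^b(X)$ such that:

- $\mathcal H^a(B)=0$ for $a<-1$;
- $\mathcal H^{-1}(B)$ is zero, or torsion-free with $\mu_{\max}\le-v_i$;
- $\operatorname{Hom}(\mathcal O(u_i),B)=0$.

Let $\mathcal P_i=\{P\in D^b(X):\operatorname{Hom}(P,B)=0\text{ for all }B\in\mathcal N_i\}$.

**Lemma 4.1.**

(a) *$\mathcal P_i$ is closed under extensions and under the shift $[1]$. It contains $\mathcal O(u_i)$, and it contains $\mathcal G[1]$ for every torsion-free $\mathcal G$ with $\mu_{\min}(\mathcal G)>-v_i$.*

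(b) *$\mathcal P_i$ contains all sheaves of finite length, and it contains $\mathcal G(u_i)$ for every bounded globally generated sheaf $\mathcal G$.*

(c) *Let $\mathcal G$ be a bounded vector bundle and $l\ge0$ a bounded integer with $\mathcal G(lc)$ globally generated. Then $\mathcal P_i\otimes\mathcal G\subset\mathcal P_{i+l}$ whenever $i+l\le m$. In particular, $\mathcal P_i\subset\mathcal P_{i+1}$.*

(d) *A sheaf $A\in\mathcal P_i$ is an iterated extension of quotients of $\mathcal O(u_i)$, and $A\otimes\omega_X(v_i)$ has no higher cohomology.*

*Proof.* (a) We have $\mathcal N_i[-1]\subset\mathcal N_i$, and $\operatorname{Hom}(\mathcal G[1],B)=\operatorname{Hom}(\mathcal G,\mathcal H^{-1}(B))$ for $B\in\mathcal N_i$.

(b) Skyscraper sheaves and the sheaves $\mathcal G(u_i)$ are quotients of sums of copies of $\mathcal O(u_i)$, with kernels satisfying $\mu_{\min}\ge u_i-O(1)$. Apply (a).

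(c) Let $B\in\mathcal N_{i+l}$. Since $\mathcal G^\vee$ embeds in a sum of copies of $\mathcal O(lc)$, the sheaf $\mathcal H^{-1}(B\otimes\mathcal G^\vee)$ has $\mu_{\max}\le-v_i$. By (b), $\mathcal G(u_i)=\mathcal G(lc)(u_{i+l})$ lies in $\mathcal P_{i+l}$. Hence $B\otimes\mathcal G^\vee\in\mathcal N_i$.

(d) Every nonzero quotient of $A$ receives a nonzero map from $\mathcal O(u_i)$, since otherwise it would lie in $\mathcal N_i$. As $A$ is noetherian, this gives the filtration. Both $\mathcal O(-v_i)$ and $\mathcal O(-v_i)[1]$ lie in $\mathcal N_i$, because $H^0$ and $H^1$ of $\mathcal O(-u_i-v_i)$ vanish. Serre duality gives the last assertion. ∎

**Lemma 4.2.** *There are a vector bundle $A_i\in\mathcal P_i$ and a map $\tau_i:A_i\to W$ whose cone $B_i$ lies in $\mathcal N_i$. Moreover:*

(a) *$0\le\deg A_i\le C_0p$ and $\operatorname{rk}A_i\le C_0/\delta$.*

(b) *$\operatorname{ch}_2(A_i)\ge h^0(W)-C_0\delta p^2-O(p)$.*

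(c) *For every morphism $g:Z\to X$, the sheaf $\ker(g^*\tau_i)$ embeds in a sum of copies of $g^*\big(\omega_X(u_i+2)\big)$.*

*Proof.* Write $u=u_i$ and $v=v_i$. Consider maps $\tau:A\to W$, with $A$ a sheaf in $\mathcal P_i$, whose kernel is zero or torsion-free with $\mu_{\max}\le-v$. The zero sheaf is an example. Any such $A$ is torsion-free, and $\deg A\le\deg\operatorname{im}\tau\le C_0p$.

Choose one of maximal degree. By Lemma 4.1(b) we may replace it by its double dual, so $A$ is a vector bundle. Let $B$ be the cone of $\tau$. We must show that every map $\xi:\mathcal O(u)\to B$ is zero.

Pulling back the triangle $A\to W\to B$ along $\xi$ gives an extension
$$0\to A\to A^+\to\mathcal O(u)\to0$$
and a map $\tau^+:A^+\to W$ extending $\tau$. Let $N\subset\ker\tau^+$ be the part of the Harder–Narasimhan filtration with slopes greater than $-v$. By Lemma 4.1(a), $A^+/N\to W$ is again one of the maps under consideration. Maximality gives $\deg N\ge u$.

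On the other hand, $N\cap A\subset\ker\tau$ has negative degree unless it is zero, and the image of $N$ in $\mathcal O(u)$ has degree at most $u$. So $N\cap A=0$, and $N$ has finite colength in $\mathcal O(u)$. Then the vector bundle $A$ has finite colength in the torsion-free sheaf $A^+/N$, which forces equality. Thus $N\cong\mathcal O(u)$ splits the extension and is killed by $\tau^+$. This means that $\xi=0$.

(a) Lemma 4.1(d) gives $\deg A\ge u\operatorname{rk}A$.

(b) The map $H^0(A(-u))\to H^0(W(-u))$ is surjective. By Lemma 4.1(d) and (1),
$$\chi(A\otimes\omega_X(v))=h^0(A\otimes\omega_X(v))\ge h^0(A(-u))\ge h^0(W)-C_0\delta p^2-O(p).$$
The class $c_1(A)$ is effective of degree $O(p)$, so its intersection with any bounded divisor is $O(p)$. Riemann–Roch gives
$$\chi(A\otimes\omega_X(v))=\operatorname{ch}_2(A)+H^2\big(v\deg A+\tfrac12v^2\operatorname{rk}A\big)+O(p).$$
By (a), the middle term is at most $C_0\delta p^2+O(p)$.

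(c) Put $P=B^\vee[1]\otimes\omega_X(u+2)$. Its top cohomology sheaf is $\mathcal H^0(P)=\mathcal C\otimes\omega_X(u+2)$, where $\mathcal C=\operatorname{coker}(W^\vee\to A^\vee)$. Serre duality and Lemma 4.1 give
$$\mathbb H^1(P(-1))=\operatorname{Hom}(\mathcal O(u+1),B)^*=0,\qquad \mathbb H^2(P(-2))=\operatorname{Hom}(\mathcal O(u)[1],B)^*=0.$$
Let $z$ be a finite intersection of two members of $|H|$. Its Koszul resolution shows that $\mathbb H^0(P)\to H^0(\mathcal H^0(P)|_z)$ is surjective. Every point lies on such a $z$, so $\mathcal H^0(P)$ is globally generated. Since $\ker g^*\tau=\mathcal Hom(g^*\mathcal C,\mathcal O_Z)$, assertion (c) follows. ∎

Because $B_i$ and $B_i[-1]$ lie in $\mathcal N_i$, we have a universal property:
$$\text{every map }P\to W\text{ with }P\in\mathcal P_i\text{ lifts uniquely to }A_i.\tag{6}$$

### Step 2. A flat connection with bounded poles

For $i\le j$, property (6) gives a map $\iota:A_i\to A_j$ over $W$. Its kernel lies in $\ker\tau_i$, and its cokernel is a quotient of $A_j$. Therefore
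$$\deg A_j-\deg A_i\ge\delta p\,(\operatorname{rk}\ker\iota+\operatorname{rk}\operatorname{coker}\iota).\tag{7}$$
Let $\lambda=2C_0p/m=O(1)$, with $C_0$ as in Lemma 4.2(a). Fix an index $i$ maximizing $\deg A_i-\lambda i$. Then $i\le m/2$, and $\deg A_j-\deg A_i\le\lambda(j-i)$ for all $j\ge i$.

Write $A=A_i$, $\tau=\tau_i$, $u=u_i$ and $r=\operatorname{rk}A$, and let $Q$ be the generic fibre of $A$. If $j-i\ge0$ is bounded, (7) shows that $\iota$ is generically an isomorphism. The divisor $Z_j$ of $\det\iota$ has bounded degree, so it is bounded, and
$$A\subset A_j\subset A(Z_j)\subset Q.\tag{8}$$

We will use the following observation three times.

> **(Z)** Let $Z$ be a bounded divisor on $X$. A linear map $g:A\to A\otimes\Omega^a_X(Z)$ with $\tau g=0$ is zero.

Indeed, $\mu_{\min}(A)\ge\delta p$, while $\mu_{\max}(\ker\tau\otimes\Omega^a_X(Z))\le-\delta p+O(1)$. For a rational map $g$, the bound on its poles need only be checked in codimension one on $X$.

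Consider the bundle of first jets,
$$0\to A\otimes\Omega^1_X\to J^1A\to A\to0.$$
The operator $\nabla^{\rm can}\circ\tau$ defines a linear map $J^1A\to W\otimes\Omega^1_X$ restricting to $\tau\otimes1$. By Lemma 4.1(c), both $A\otimes T_X$ and $A\otimes\Omega^1_X\otimes T_X$ lie in $\mathcal P_{i+1}$, and hence so does $J^1A\otimes T_X$. By (6), our map lifts to $J^1A\to A_{i+1}\otimes\Omega^1_X$. By uniqueness, the lift restricts to $\iota\otimes1$. It therefore defines a rational connection
$$\nabla:A\to A\otimes\Omega^1_X(Z_{i+1})$$
for which $\tau$ is horizontal. The curvature is linear, has bounded poles and is killed by $\tau$. By (Z), $\nabla$ is flat.

### Step 3. The connection has regular singularities

Resolve $Z_{i+1}$ over $\mathbb K$. This gives a bounded birational morphism $\pi:Y\to X$ and a bounded snc divisor $D$ containing the exceptional curves and the preimage of $Z_{i+1}$. Put $\Theta=T_Y(-\log D)$, and define coherent subsheaves of $Q$ on $Y$ by
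$$\Lambda_0=\pi^*A,\qquad\Lambda_{l+1}=\Lambda_l+\nabla_\Theta\Lambda_l.$$
Since $\tau$ is horizontal, it maps every $\Lambda_l$ into $\pi^*W$. We will show that this chain stabilizes.

*Positivity of the quotients.* As $\nabla$ is flat, $\operatorname{gr}=\bigoplus\Lambda_l/\Lambda_{l-1}$ is a graded quotient of the $\operatorname{Sym}\Theta$-module $\operatorname{Sym}\Theta\otimes\Lambda_0$. For some bounded $z$, the ideal $\mathcal O(-zD)$ kills $\operatorname{gr}_1$, and hence every $\operatorname{gr}_l$ with $l\ge1$. Pass from $0$ to $zD$ by adding one component $C$ at a time. This filters each such $\operatorname{gr}_l$ with quotients
$$\mathcal S_l=\mathcal O(-Z)\operatorname{gr}_l\big/\mathcal O(-Z-C)\operatorname{gr}_l,\qquad 0\le Z<Z+C\le zD.$$
Each $\mathcal S_l$ is a sheaf on $C$, and is a quotient of $(\operatorname{Sym}^l\Theta\otimes\Lambda_0(-Z))|_C$.

Choose coordinates $x,y$ at the generic point of $C$, with $C=\{x=0\}$. The completed local ring is $\kappa[[x]]$, where $\kappa$ is the function field of $C$. In a basis of $\Lambda_0$, the matrices of $\mathsf e=x\partial_x$ and $\partial=\partial_y$ have poles of order at most $z$. Taking ultraproducts of their Laurent coefficients gives a flat connection as in §2.3, over a differential field of characteristic zero.

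By Lemma 2.2, that connection satisfies $\operatorname{gr}_{l_0+1}=\mathsf e\operatorname{gr}_{l_0}$ for some $l_0\ge1$. This equality is a rank condition on finitely many Laurent coefficients of the matrices of the operators $\mathsf e^a\partial^b$. So it holds for almost all $n$. Thus, in characteristic $p$, we have $\operatorname{gr}_{l+1}=\mathsf e\operatorname{gr}_l$ at the generic point of $C$ for all $l\ge l_0$, with $l_0$ bounded.

The restriction of $x\partial_x$ is a *global* section of $\Theta|_C$, dual to the residue map. Its powers give generically surjective maps $\mathcal S_{l_0}\to\mathcal S_l$ for all $l\ge l_0$. By Lemma 4.1(d), $\mu_{\min}(\Lambda_0|_C)\ge uH\cdot C$, where slope on a curve means degree divided by rank. Consequently there is a bounded $b\ge0$, independent of $l$, such that each $\mathcal S=\mathcal S_l$ satisfies
$$\text{every nonzero locally free quotient of }\mathcal S\text{ on }C\text{ has slope}\ \ge uH\cdot C-b.\tag{9}$$
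Call a coherent sheaf on a component $C$ of $D$ a *layer* if it satisfies (9). Sheaves of finite length on $C$ are layers.

*A vanishing statement.* Let $K_\pi=K_Y-\pi^*K_X$, an effective exceptional divisor. We choose a bounded effective exceptional divisor $G$, and then an index $j$ with $j-i$ bounded, such that
$$R^1\pi_*\mathcal O(-G)=0,\qquad A\otimes\pi_*\mathcal O(-G)\in\mathcal P_j,$$
and such that every component $C$ of $D$ satisfies
$$(u-u_j)H\cdot C-G\cdot C>b+(K_Y+C+2H)\cdot C.\tag{10}$$
Taking $-G$ sufficiently $\pi$-ample gives the first condition, and gives (10) for exceptional $C$. Taking $j-i$ large then gives (10) for the other components. It also gives the second condition, by Lemma 4.1(a),(c) applied to a two-term locally free resolution of $\pi_*\mathcal O(-G)$.

Put $B'=\pi^!B_j=[\pi^*A_j\to\pi^*W]\otimes\mathcal O(K_\pi)$, in degrees $-1,0$. Duality for $\pi$ gives
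$$\operatorname{Hom}(\Lambda_0(-G),B')=\operatorname{Hom}(A\otimes\pi_*\mathcal O(-G),B_j)=0.$$
For a layer $\mathcal S$ on $C$, duality for the inclusion $C\subset Y$ gives
$$\operatorname{Hom}_Y(\mathcal S(-G),B')=\operatorname{Hom}_C\big(\mathcal S(-G),\ \ker(\pi^*\tau_j|_C)\otimes\mathcal O(K_\pi+C)\big).$$
By Lemma 4.2(c), the target sheaf embeds in a sum of line bundles of degree $(u_j+2)H\cdot C+(K_Y+C)\cdot C$. So this group vanishes by (9) and (10). It follows that $\operatorname{Hom}(\Lambda_l(-G),B')=0$ for every $l$.

*Stabilization.* The map $\Lambda_l(-G)\to\pi^*W(K_\pi)$ therefore lifts to $\pi^*A_j(K_\pi)$. By (8) and (Z), the lift is the identity on $Q$. Thus every $\Lambda_l$ lies in $\pi^*A_j(K_\pi+G)$, and the chain stabilizes.

Let $\Lambda$ be the double dual of its union. It is a vector bundle with a logarithmic connection along $D$. It maps horizontally to $\pi^*W$, and $\Lambda/\Lambda_0$ is filtered by layers. Hence
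$$\pi^*A\subset\Lambda\subset\pi^*A_j(K_\pi+G),\qquad\operatorname{Hom}(\Lambda(-G),B')=0.\tag{11}$$
By (8) and (11), the sum of the ranks of these layers is bounded. A layer $\mathcal S$ on $C$ has $\chi(\mathcal S)\ge(1-g(C)-b)\operatorname{rk}\mathcal S$. Also, any quotient of $\Lambda|_C$ is filtered by quotients of $\Lambda_0|_C$, quotients of layers on $C$, and sheaves of finite length. We conclude that
$$\chi(\Lambda)\ge\chi(A)-O(1),\qquad\mu_{\min}(\Lambda|_C)\ge-b\quad\text{for each component }C\text{ of }D.\tag{12}$$

### Step 4. The $p$-curvature is nilpotent

Let $\psi$ be the $p$-curvature of $\Lambda$. Since $W$ has zero $p$-curvature, $\tau\psi=0$. Choose a lift of $(Y,D)$ to $W_2$, with data $\zeta_\alpha,h_{\alpha\beta}$ as in (4).

Put $\mathcal K=\mathcal H^{-1}(B')$. By the inclusion in (11), the endomorphisms $\psi(h_{\alpha\beta})$ form a cocycle with values in $\mathcal Hom(\Lambda(-G),\mathcal K)$. The truncation triangle of $B'$ gives an injection
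$$\operatorname{Ext}^1(\Lambda(-G),\mathcal K)\hookrightarrow\operatorname{Hom}(\Lambda(-G),B')=0.$$
Hence $\psi(h_{\alpha\beta})=g_\alpha-g_\beta$ for maps $g_\alpha:\Lambda(-G)\to\mathcal K$ on $U_\alpha$. View these maps as endomorphisms of $Q$.

Since $\psi$ is horizontal, (4) shows that the forms $\psi(\zeta_\alpha)-\nabla g_\alpha$ agree on overlaps. They define an $\operatorname{End}(Q)$-valued one-form that is killed by $\tau$. Its poles are bounded, by (8) and (11). So (Z) gives
$$\psi(\zeta_\alpha)=\nabla g_\alpha.\tag{13}$$

Let $x_1,x_2$ be étale coordinates at the generic point, and put $\psi_a=\psi(\partial_{x_a})$. Fix $l\ge0$. The functions $t_a=\operatorname{tr}(\psi_1^l\psi_a)$ have zero differential, so they are $p$-th powers. Multiply (13) by the horizontal endomorphism $\psi_1^l$ and take traces. By (4), the form
$$t_1x_1^{p-1}dx_1+t_2x_2^{p-1}dx_2$$
is exact. Applying the Cartier operator gives $t_1=t_2=0$.

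Thus all positive powers of $\psi_1$ have trace zero. Since $r<p$, the operator $\psi_1$ is nilpotent. The same argument applies to $\psi_2$, so $\psi$ is nilpotent.

### Step 5. Making the residues nilpotent

Choose a bounded integer $N$ so large that
$$\frac r{N^2}\sum_{C\subset D}|C^2|\le\delta,\qquad\frac{D\cdot H}N\le\frac{\delta H^2}2.\tag{14}$$
Apply Kawamata's covering lemma [Laz, 4.1.12] over $\mathbb K$. It gives a bounded finite cover $\sigma:Y'\to Y$ with $Y'$ smooth and $\sigma^*D=ND'$, where $D'$ is snc and the reduced preimage of each component of $D$ is smooth. Put $\rho=\pi\sigma$.

A component $\Gamma$ of $D'$ over $C$ satisfies $N\Gamma^2=\deg(\Gamma/C)\,C^2$. Hence
$$\sum_{\Gamma\subset D'}|\Gamma^2|=\frac{\deg\rho}{N^2}\sum_{C\subset D}|C^2|.\tag{15}$$

Start with $M=\sigma^*\Lambda$, which has a logarithmic connection along $D'$ with nilpotent $p$-curvature. By (3), the eigenvalues of its residue along $\Gamma$ lie in $\mathbb F_p$. Write $M|_\Gamma=\bigoplus_{a=0}^{p-1}M_a$ for the generalized eigenspace decomposition. Logarithmic vector fields preserve it, because they commute with the residue.

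Define $M\subset M^+\subset M(\Gamma)$ by $M^+/M=M_a(\Gamma)$. Then $M^+$ is a vector bundle with a logarithmic connection, and there is an exact sequence
$$0\to M|_\Gamma/M_a\to M^+|_\Gamma\to M_a(\Gamma)\to0.\tag{16}$$
This operation replaces the eigenvalue $a$ along $\Gamma$ by $a-1$. It does not change the eigenvalues along other components. Perform it for $a=p-1,p-2,\dots,1$ along each component, and call the resulting bundle $M$. Its residues are nilpotent, and
$$\sigma^*\Lambda\subset M\subset\sigma^*\Lambda((p-1)D').$$

The rational map $\tau:M\to\rho^*W$ remains regular at every stage. Indeed, $\rho^*W$ has zero residue, so the horizontal map $\tau|_\Gamma$ kills $M_a$ for $a\ne0$. Thus $\tau$ extends from $M$ to $M^+$.

We now estimate the Euler characteristic. Maps of bounded degree are separable, so by (12) we start with $\mu_{\min}(M|_\Gamma)\ge-O(1)$. By (16), an operation along $\Gamma$ lowers this minimal slope by at most $|\Gamma^2|$. An operation along another component does not lower it, since $M|_\Gamma\to M^+|_\Gamma$ is then generically an isomorphism. Each of the fewer than $p$ operations along $\Gamma$ therefore changes $\chi(M)$ by
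$$\chi(M_a(\Gamma))\ge-rp|\Gamma^2|-O(1).$$
By (14) and (15), the final bundle satisfies
$$\chi(M)\ge\chi(\sigma^*\Lambda)-\delta p^2\deg\rho-O(p).$$
The first Chern classes of $A$, $\Lambda$, $\sigma^*\Lambda$ and $M$ meet every bounded divisor in $O(p)$. So $\chi=\operatorname{ch}_2+O(p)$ for these bundles. With (12) and Lemma 4.2(b), this gives
$$\frac{\operatorname{ch}_2(M)}{\deg\rho}\ge h^0(W)-C_0\delta p^2-O(p).\tag{17}$$

### Step 6. Passing to characteristic zero

Let $\mathcal K'=\ker(M\to\rho^*W)$. By (11),
$$\mathcal K'\subset\ker(\rho^*\tau_j)\otimes\mathcal O\big(\sigma^*(K_\pi+G)+pD'\big).$$
Away from the curves contracted by $\rho$, we have $\ker\rho^*\tau_j=\rho^*\ker\tau_j$. Separable pullback preserves slope semistability. So by (14), every nonzero subsheaf $\mathcal G\subset\mathcal K'$ satisfies
$$\frac{c_1(\mathcal G)\cdot\rho^*H}{\operatorname{rk}\mathcal G}\le\Big(-v_jH^2+\frac pN\,D\cdot H\Big)\deg\rho+O(1)\le-\frac{\delta p}2+O(1),$$
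where $H^2$ and $D\cdot H$ are computed on $Y$.

Fix a bounded ample divisor $L_0$ on $Y'$. By Lemma 4.2(c), the $L_0$-slopes of these subsheaves are at most $O(p)$. Hence $\mathcal K'$ is $L$-negative for $L=L_0+a\rho^*H$, with $a$ a sufficiently large bounded integer.

A nonzero torsion-free quotient of $M$ contains a quotient of $\rho^*A$ of the same rank. By Lemma 4.1(d), its first Chern class is a positive multiple of $\rho^*H$ plus an effective class. So $M^\vee$ is also $L$-negative.

Lift $(Y',D')$ to $W_2$. By Steps 4 and 5 and §2.2, the map $M\to\rho^*W=F^*\rho^*V$ is the inverse Cartier transform of a Higgs morphism
$$\varphi:(E,\theta)\to(\rho^*V,0).$$
The bundles $\ker\varphi$ and $E^\vee$ are $L$-negative, so this is a Higgs datum in characteristic $p$.

We claim that it is bounded. The rank of $E$ is bounded, and $c_1(E)=c_1(M)/p$ meets each bounded divisor in $O(1)$. The number $\operatorname{ch}_2(E)=\operatorname{ch}_2(M)/p^2$ is bounded below by (17) and above by Lemma 3.2. Thus the Hilbert polynomial of $E^\vee$ lies in a finite set. Lemma 3.1 bounds $\mu_{\max}(E^\vee)$ from above.

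On the fibres of a smooth projective family over a base of finite type over $\mathbb Z$, torsion-free sheaves with fixed Hilbert polynomial and $\mu_{\max}$ bounded above form a bounded family [Ma, Lan]. Hence $E$ is bounded. So are $\theta$ and $\varphi$, being maps between bounded sheaves.

The datum therefore comes from one over $\mathbb K$. Negativity holds there, because an invariant subsheaf violating it would specialize. Spread this datum out over a finitely generated $k_0$-subalgebra of $\mathbb K$, and specialize to a general $k$-point over the inclusion $k_0\subset k$. By openness, we obtain a Higgs datum over $k$ with the same $\operatorname{ch}_2(E)$ and $\deg\rho$.

Dividing (17) by $p^2$ now gives $\widehat h(V)\ge\bar h-C_0\delta$. Since $C_0$ is independent of $\delta$, we get $\widehat h(V)\ge\bar h$. Together with (5), this proves (2), and hence Theorem C. ∎

## 5. Hilbert–Kunz multiplicities

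### Proof of Theorem A

*Reductions.* By the associativity formula we may assume that $R$ is a domain, of dimension $d$. If $d<2$, we adjoin variables to both $R$ and $I$ until $d=2$; this does not change $e_{HK}$. After making the action effective and passing to a subtorus, we may assume that $\dim\mathbb T=d-2$.

We may also replace $R$ by its normalization. The extended ideal has finite colength, and $\lim_q q^{-d}\ell(R_s/I_s^{[q]})$ is unchanged.

Choose a normal projective equivariant compactification $P$ of $\operatorname{Spec}R$. Let $\mathcal I$ be the ideal sheaf on $P$ of the finite subscheme defined by $I$. Choose an ample linearized line bundle $\mathcal L$ such that $\mathcal I\otimes\mathcal L$ is generated by weight vectors $g_1,\dots,g_n$.

Consider the Koszul complex of $g_1^q,\dots,g_n^q$, twisted by $\mathcal L^{(n+1)q}$. Its homology sheaves have finite length, and for large $p$ its terms have no higher cohomology. Therefore
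$$\ell(R_s/I_s^{[q]})=\dim\operatorname{coker}\Big(H^0(\mathcal L_s^{nq})^{\oplus n}\xrightarrow{(g_i^q)}H^0(\mathcal L_s^{(n+1)q})\Big).\tag{18}$$

*Passing to a surface.* The normal ring $\mathbf R=\bigoplus_{a\ge0}H^0(P,\mathcal L^a)$ has dimension $d+1$. It is effectively graded by $\mathbb Z\times\mathbb Z^{d-2}$, with degree zero part $k$. Let $\Sigma$ be its weight cone.

By Altmann–Hausen [AH, Theorems 3.1 and 3.4], there are a normal projective surface $X$ and a piecewise linear map $\mathfrak D$ from the rational points of $\Sigma$ to $\mathbb Q$-Cartier divisors on $X$ such that
$$\mathbf R_\chi=H^0(X,\mathcal O(\lfloor\mathfrak D(\chi)\rfloor))$$
for all lattice points $\chi\in\Sigma$, with multiplication taken in $k(X)$. Moreover, the relative spectrum of $\bigoplus\mathcal O(\lfloor\mathfrak D(\chi)\rfloor)$ is proper and birational over $\operatorname{Spec}\mathbf R$.

Pulling $\mathfrak D$ back to a resolution, we may take $X$ smooth. Properness, birationality and normality spread out, so the same description holds at general $s$. We extend $\mathfrak D$ to the real points of $\Sigma$ by continuity.

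Let $g_i$ have degree $\chi_i$ and correspond to $\gamma_i\in k(X)$. Let $\Delta$ be the slice of $\Sigma$ on which the first coordinate is $n+1$. It is a polytope of dimension $d-2$. For $w\in\Delta$, put $J(w)=\{i:w-\chi_i\in\Sigma\}$. This set is locally constant outside finitely many hyperplanes in $\Delta$. On $X_s$, define
$$\mathcal K_{q,w}=\ker\Big(\bigoplus_{i\in J(w)}\mathcal O(\lfloor q\mathfrak D(w-\chi_i)\rfloor)\xrightarrow{(\gamma_i^q)}\operatorname{Rat}(X_s)\Big),$$
where $\operatorname{Rat}(X_s)$ is the sheaf of rational functions, and put
$$\Phi_{s,q}(w)=q^{-2}\Big(h^0(\lfloor q\mathfrak D(w)\rfloor)-\sum_{i\in J(w)}h^0(\lfloor q\mathfrak D(w-\chi_i)\rfloor)+h^0(\mathcal K_{q,w})\Big).$$
Decomposing (18) into weight spaces gives
$$q^{-d}\ell(R_s/I_s^{[q]})=q^{-(d-2)}\sum_{w\in\Delta\cap q^{-1}\mathbb Z^{d-1}}\Phi_{s,q}(w).\tag{19}$$

*Equicontinuity.* Fix an effective divisor $Z$, linearly equivalent to a multiple of $H$, containing the supports of all the divisors $\mathfrak D(\chi)$. Each sheaf in the definition of $\Phi_{s,q}(w)$ embeds in $\mathcal O(Cq)^{\oplus n}$, for a constant $C$. If $J(w)=J(w')$, each sheaf for $w'$ lies between the twists by $\pm tZ$ of the corresponding sheaf for $w$, where $t=O(q|w-w'|+1)$. By (1), the functions $\Phi_{s,q}$ are uniformly bounded, and for such $w,w'$,
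$$|\Phi_{s,q}(w)-\Phi_{s,q}(w')|=O\big(|w-w'|+1/q\big).\tag{20}$$

*Convergence at rational points.* Fix a rational $w$. Choose an alteration $\nu:X'\to X$ over $k$ on which $\mathfrak D(w)$ and the $\mathfrak D(w-\chi_i)$, for $i\in J(w)$, become integral. Form the same sheaves on $X'_s$ from the pulled-back divisors. Since Frobenius is flat, they are the pullbacks under $F^e$ of fixed vector bundles. So Theorem C applies to them.

Choose a basis of $k(X')$ over $k(X)$. By the projection formula there is a fixed divisor $Z'$ such that, for each of our finitely many $\mathbb Q$-divisors $\mathfrak E$ and all $q$,
$$\mathcal O(\lfloor q\mathfrak E\rfloor-Z')^{\oplus\deg\nu}\subset\nu_*\mathcal O(q\nu^*\mathfrak E)\subset\mathcal O(\lfloor q\mathfrak E\rfloor+Z')^{\oplus\deg\nu}.$$
These inclusions spread out and commute with multiplication by $\gamma_i^q$, so they induce corresponding inclusions of the kernels. By (1), each $h^0$ on $X'_s$ equals $\deg\nu$ times the corresponding $h^0$ on $X_s$, up to $O(q)$. Hence $\Phi_{s,q}(w)$ converges, uniformly in $q$, to a number independent of $q$.

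*Conclusion.* Cover $\Delta$ by small rational cubes. Those meeting the boundary of $\Delta$ or the exceptional hyperplanes have arbitrarily small total volume. On each of the others, (20) lets us replace $\Phi_{s,q}$ by its value at one rational point. Thus, for each $\varepsilon>0$, there is a dense open subset of $S$ on which (19) varies by less than $\varepsilon$ over all $s$ and $q$. Letting $q\to\infty$ shows that $e_{HK}(I_s)$ converges. ∎

### Proof of Corollary B

For (1), take $\mathbb T$ trivial.

For (2), take $\mathbb T=\mathbb G_m$. In the normal Gorenstein case, let $J$ be a homogeneous parameter ideal. The $F$-signature of $R_s$ is $e_{HK}(J_s)-e_{HK}(J_s:\mathfrak m_s)$ by [HuL], and the colon ideal commutes with reduction at general $s$.

For (3), the polynomial $f$ is an eigenvector of a subtorus of $\mathbb G_m^n$ of dimension at least $n-2$. Fix positive integers $a$ and $N$. After an isogeny, this torus acts on $R=k[x,z]/(z^N-f)$, with general orbits of codimension at most two, and it preserves $I=(x_1,\dots,x_n,z^a)$. Using the basis $1,z,\dots,z^{N-1}$ of $R$ over $k[x]$, we find
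$$e_{HK}(I_s)=N\big(1-s(f_s^{a/N})\big).$$
So $s(f_s^t)$ converges for every rational $t$, by Theorem A.

Finally, the colengths of $(\mathfrak m^{[q]},f_s^l)$ and $(\mathfrak m^{[q]},f_s^{l+1})$ differ by at most the colength of $(\mathfrak m^{[q]},f_s)$, which is at most $(\deg f)q^{n-1}$. The functions $t\mapsto s(f_s^t)$ are therefore uniformly Lipschitz, and they converge uniformly on $[0,1]$. ∎
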